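\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\p}{\mathfrak p}
\newcommand{\gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\rt}{\mathrm{R}_t}
\newcommand{\cl}{\mathrm{Cl}}
\newcommand{\const}{\mathrm{const}}
\newcommand{\G}{\mathcal G}
\newcommand{\F}{\mathcal F}
\newcommand{\C}{\mathcal C}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\oo}{\mathcal O}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
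\newtheorem{definition}[theorem]{Definition}

\title{Steinitz classes of tame Galois extensions with solvable Galois group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textsc{Abstract -} {\small Let $k$ be a number field and let $G$ be a finite solvable group. We prove that the Steinitz classes of the tame $G$-Galois extensions of $k$ form a subgroup $\rt(k,G)$ of the class group. If $G$ has odd order, this subgroup is the candidate $\W(k,G)$ of Caputo and Cobbe, which answers their question. If $G$ has even order, it lies between $\W(k,G)^2$ and $\W(k,G)$, and we give a closed formula for it when $k(\mu_{2^\infty})/k$ has no nontrivial unramified subextension. The main tool is a criterion for an embedding problem with solvable kernel to have a solution with prescribed local behaviour, all of whose other ramified primes split completely in a given field.}

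\section{Introduction}

The ring of integers of a finite extension $K$ of a number field $k$ is a projective $\oo_k$-module. It is determined by its rank and by the class of its top exterior power in $\cl(k)$, the Steinitz class $\st(K/k)$. For a finite group $G$, let $\rt(k,G)$ be the set of Steinitz classes of the tame Galois extensions of $k$ with group $G$. The following is a standard conjecture (see \cite{BGS}).

\begin{conjecture}\label{conj}
The set $\rt(k,G)$ is always a subgroup of $\cl(k)$.
\end{conjecture}

Caputo and Cobbe \cite{CC} proposed a description of this set. For $\tau\in G$ of order $o(\tau)$, put $i(\tau)=(o(\tau)-1)\#G/o(\tau)$. Let $E_\tau$ be the subfield of $k(\mu_{o(\tau)})$ fixed by the $k$-automorphisms $\zeta\mapsto\zeta^j$ for which $\tau^j$ is conjugate to $\tau$. With $W(k,E)=N_{E/k}\cl(E)$, set
\[\W(k,G)=\prod_{\tau\ne1}W(k,E_\tau)^{i(\tau)/2},\qquad \V(k,G)=\prod_{\tau\ne1}W(k,E_\tau)^{i(\tau)}.\]
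For odd $i$, the symbol $W^{i/2}$ stands for the group of classes whose square lies in $W^i$. Thus $\W(k,G)^2\subseteq\V(k,G)$. By \cite[Proposition 2.12 and Theorem 2.13]{CC}, the class of a prime with inertia group $\langle\tau\rangle$ in a tame $G$-extension belongs to $W(k,E_\tau)$, and
\begin{equation}\label{upper}\rt(k,G)\subseteq\W(k,G)\end{equation}
(see also \cite{Mc2}). An extension satisfies $P(s)$ if it is tame, has no nontrivial unramified subextension, and has discriminant prime to that of $k(\mu_s)/\Q$. The group $G$ is called \emph{very good} if, for every $k$ and $s$, every class of $\W(k,G)$ is the Steinitz class of a $G$-extension satisfying $P(s)$. Caputo and Cobbe ask whether all groups of odd order are very good \cite[Question 2.18]{CC}.

For abelian groups, Conjecture \ref{conj} follows from the work of McCulloh \cite{Mc}, and explicit formulas are given in \cite{En} and \cite{Co2}. The question just mentioned is answered in \cite{CC} for $A'$-groups of odd order and for groups of order dividing $\ell^4$, with $\ell$ an odd prime. One more family is treated in \cite{CM}, and \cite{CC} lists the many results on other special families. The most general result we know is due to Agboola and McCulloh \cite{AM}. Their theorem on Galois module classes implies Conjecture \ref{conj} when $\#G$ is odd and prime both to the class number of $k$ and to the number of roots of unity in $k$.

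In this paper we prove Conjecture \ref{conj} for \emph{every solvable group over every number field} (Theorem \ref{main}), and we show that \emph{every group of odd order is very good} (Theorem \ref{odd}). For solvable groups of even order, $\rt(k,G)$ and $\W(k,G)$ can differ only in their $2$-parts. Theorem \ref{formula} gives the $2$-part of $\rt(k,G)$ under a condition on $k$ which holds, for example, if $k$ has odd discriminant. We do not settle the conjecture for nonsolvable groups; in full generality it contains the inverse Galois problem.

The Steinitz class depends on all the ramified primes, so it is not enough to prescribe finitely many completions. For solvable groups the latter problem was solved by Demeio \cite{De}, after Harpaz and Wittenberg \cite{HW} had treated supersolvable groups. We need a refinement in which every other ramified prime splits in a given field, for instance the Hilbert class field. Section \ref{nec} gives a necessary condition for this, in terms of invariants of the type introduced by Kim \cite{Ki}. Section \ref{constr} shows that the condition is sufficient.

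The proof does not use the results of \cite{De} or \cite{HW}, but it borrows ideas from them. The induction through abelian quotients of the kernel is that of \cite{HW}. The use of third differences on a grid, together with a combinatorial principle of A.~Smith, comes from \cite{De}. Cyclic decomposition groups and the pigeonhole choice of auxiliary primes go back to Scholz, Reichardt and Shafarevich (see \cite[Chapter IX]{NSW}, and \cite{KLR} for a related density argument). The last step is a form of Harari's formal lemma \cite{Ha}.

Sections \ref{secodd} and \ref{seceven} apply the criterion to Steinitz classes. In odd order the obstructions coming from different primes can be made to cancel. In even order they cannot always be, and the real and dyadic places need a separate study.

\section{A necessary condition for embedding problems with prescribed ramification}\label{nec}

Let $\Gamma$ be the absolute Galois group of $k$, and fix a decomposition group $\Gamma_v\subseteq\Gamma$ at each place $v$. Homomorphisms and cochains are continuous, and cochains are inhomogeneous and normalized. Coefficient modules, including $\mu_m$, are written additively. We fix an isomorphism of abstract groups between the group of all roots of unity and $\Q/\Z$, and use it whenever a root of unity is compared with a local invariant.

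Local conditions are imposed up to conjugation, and we shall need to keep track of the conjugating elements. Let $\Pi$ be the free profinite product of $\Gamma$ with the free profinite group on symbols $e_v$, one for each place. A homomorphism from $\Pi$ to a finite group is given by its restriction to $\Gamma$ and by arbitrary values at the $e_v$, almost all trivial. The same holds for $1$-cocycles. We regard modules and cochains for $\Gamma$ as modules and cochains for $\Pi$ through the retraction $e_v\mapsto1$. For $i\geq2$, restriction identifies $H^i(\Pi,\mu_m)$ with $H^i(\Gamma,\mu_m)$ \cite[IV.1]{NSW}. If $c$ is a cochain or a homomorphism on $\Pi$, then $c_v$ denotes its pullback along
\[\Gamma_v\to\Pi,\qquad g\mapsto e_vge_v^{-1}.\]

A cochain on $\Gamma_v$, with $v\nmid m\infty$, is \emph{unramified} if it is inflated from the unramified quotient $\hat\Z$. An unramified $2$-cocycle with values in $\mu_m$ has invariant zero. An unramified $3$-cocycle has an unramified primitive, unique up to coboundaries.

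Let $z\in Z^3(\Pi,\mu_m)$, and for each $v$ let $t_v$ be a cochain with $dt_v=z_v$, unramified for almost all $v$. Since $H^3(\Gamma,\mu_m)$ is detected at the real places \cite[I.4.10]{Mi}, we have $z=du$ for some $u$. We put
\[\int(z,t)=\sum_v\inv_v(t_v-u_v)\in\Q/\Z.\]
By the reciprocity law for the Brauer group, this does not depend on $u$. It is additive in $(z,t)$, and it is unchanged if $m$ is replaced by a multiple.

\begin{lemma}\label{cyc}
Let $C$ be a finite cyclic group acting trivially on $\mu_m$, and suppose that $\mu_{m\#C}\subset k_v$. Then $\inv_v\psi^*u=0$ for all homomorphisms $\psi:\Gamma_v\to C$ and all $u\in Z^2(C,\mu_m)$.
\end{lemma}
\begin{proof}
For a trivial module $M$ we have $H^2(C,M)\cong M/(\#C)M$. Hence $u$ becomes a coboundary with coefficients in $\mu_{m\#C}$.
\end{proof}

\begin{definition}
A \emph{problem} consists of
\begin{enumerate}
\item an exact sequence of finite groups $1\to N\to\G\to\Delta\to1$;
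\item a homomorphism $\pi:\Pi\to\Delta$ with $\pi(\Gamma)=\Delta$, so that $\Delta=\gal(F/k)$ for a field $F$;
\item a finite set $S$ containing the archimedean places and those ramified in $F$;
\item homomorphisms $s_v:\Gamma_v\to\G$ lifting $\pi_v$, for $v\in S$.
\end{enumerate}
A place is \emph{split} if it lies outside $S$ and splits completely in $F$. An integer $m$ is \emph{admissible} if $\ker\pi$ acts trivially on $\mu_m$ and $S$ contains the places dividing $m$.

A \emph{lift} is a homomorphism $\rho:\Pi\to\G$ lifting $\pi$, such that $\rho_v=s_v$ for $v\in S$ and $\rho_v$ is unramified for every nonsplit $v\notin S$. It is a \emph{solution} if, in addition, $\rho_v$ has cyclic image for all $v\notin S$, and the images of the inertia subgroups of $\Gamma$ above the split places generate $N$. In particular $\rho(\Gamma)=\G$ for a solution.
\end{definition}

For admissible $m$, let $Z(\G,m)$ be the group of pairs $\omega=(z,(t_v)_{v\in S})$ with $z\in Z^3(\G,\mu_m)$ and $dt_v=s_v^*z$. Each $b\in C^2(\G,\mu_m)$ gives a pair $\delta b=(db,(s_v^*b)_{v\in S})$. Let $Z(\Delta,m)$ be the subgroup of pairs in which $z$ is inflated from $\Delta$. On this subgroup we define
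\[\int_\pi\omega=\int(\pi^*z,t),\]
where $t_v$ is an unramified primitive for $v\notin S$.

\begin{definition}
A \emph{formal solution of level $m$} is a homomorphism $\xi:Z(\G,m)\to\Q/\Z$ which extends $\int_\pi$ and vanishes on all the $\delta b$.
\end{definition}

Since $\Q/\Z$ is divisible, a formal solution of level $m$ exists if and only if
\begin{equation}\label{unob}
\int_\pi\delta b=0\quad\text{for all $b\in C^2(\G,\mu_m)$ with $db$ inflated from $\Delta$.}
\end{equation}

\begin{proposition}\label{necessary}
Let $n=\#N$ and suppose that $n^3$ is admissible. If the problem has a solution, then it has a formal solution of level $n^2$.
\end{proposition}
\begin{proof}
Let $\rho$ be a solution, and compute the integral in (\ref{unob}) with $u=\rho^*b$. The terms at $S$ and at the unramified places vanish. Any other place $v$ is split, so we may take $t_v=0$. As $b$ is a cocycle on the cyclic group $\rho_v(\Gamma_v)\subseteq N$, Lemma \ref{cyc} applies.
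\end{proof}

\section{Construction of solutions}\label{constr}

We now prove the converse of Proposition \ref{necessary} for solvable kernels. For the induction to work, solving the problems with abelian kernel is not enough. We must also make the invariants of the solution agree with a given formal solution.

Up to and including Proposition \ref{quad}, the kernel $N=A$ is an elementary abelian $p$-group, $m$ is a multiple of $p$ such that $mp$ is admissible, and $\xi$ is a formal solution of level $mp$. Put $A'=\Hom(A,\mu_p)$. We may assume that $\pi(e_v)=1$ for all $v$. Indeed, choose $g_v\in\Gamma$, almost all trivial, with $\pi(g_v)=\pi(e_v)$, and replace $e_v$ by $e_vg_v^{-1}$ and $\Gamma_v$ by $g_v\Gamma_vg_v^{-1}$. This changes neither the maps $\Gamma_v\to\Pi$ nor the action on $\mu_{mp}$.

Let $\F^j$ be the complex of cochains on $\G$, with values in $\mu_m$ or $\mu_{mp}$, which depend on their last $j$ arguments only through $\Delta$. By \cite[Chapter II]{HS}, restricting the other arguments to $A$ identifies the first page of the spectral sequence of this filtration with $C^j(\Delta,H^i(A,\cdot))$, compatibly with the differentials. We use the following consequences, in which $z$ is a $3$-cocycle.
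\begin{enumerate}
\item[(a)] If $z|_A$ is a coboundary, then $z-db\in\F^1$ for some $b$. Every degree $2$ class on $A$ is represented by $b|_A$ for some $b$ with $db\in\F^1$.
\item[(b)] If $z\in\F^1$, then the $z_\sigma=z(\cdot,\cdot,\sigma)$, for $\sigma\in\Delta$, are $2$-cocycles on $A$. Their commutator pairings
\[\zeta_\sigma(a,a')=z_\sigma(a,a')-z_\sigma(a',a)\]
form a cocycle $\zeta=\zeta(z)\in Z^1(\Delta,\Hom(A\otimes A,\mu_p))$. If all the $z_\sigma$ are coboundaries, then $z-db\in\F^2$ for some $b\in\F^1$.
\item[(c)] If $z\in\F^2$, then $y(\sigma,\sigma')(a)=z(a,\sigma,\sigma')$ defines a cocycle $y=y(z)\in Z^2(\Delta,A')$. If $y$ is a coboundary, then $z-db$ is inflated from $\Delta$ for some $b\in\F^1$.
\end{enumerate}
In case (c), the cocycle identity at $(g_1,g_1^{-1}ag_1,g_2,g_3)$ gives
\begin{equation}\label{affine}
z(ag_1,g_2,g_3)=z(g_1,g_2,g_3)+(g_1y(g_2,g_3))(a)\qquad(a\in A).
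\end{equation}

For $l=m$ or $mp$, let $\ZZ^j(l)$ be the finite group of cocycles $z\in\F^j$ which occur in a pair $\omega=(z,t)\in Z(\G,l)$. Given a lift $\rho$ and $z\in\ZZ^1(l)$, complete $t$ by taking $t_v=0$ at the split places and $t_v$ unramified at the other places outside $S$. Put
\begin{equation}\label{defD}
\langle\rho,\omega\rangle=\int(\rho^*z,t),\qquad D(\rho,z)=\langle\rho,\omega\rangle-\xi(\omega).
\end{equation}
Since $\xi$ extends $\int_\pi$, the value $D(\rho,z)$ does not depend on the $t_v$ with $v\in S$, and it is zero when $z$ is inflated from $\Delta$. If $db\in\F^1$, the choice $u=\rho^*b$ gives
\begin{equation}\label{Ddb}
D(\rho,db)=-\sum_{v\text{ split}}\inv_v\rho_v^*b.
\end{equation}
In particular $D(\rho,db)=0$ for $b\in\F^1$.

For a $\Delta$-module $M$, let $\C(M)$ be the group of $c\in Z^1(\Pi,M)$ such that $c_v=0$ for $v\in S$ and $c_v$ is unramified for nonsplit $v\notin S$. If $c\in\C(A)$ and $\rho$ is a lift, so is $c\rho:g\mapsto c(g)\rho(g)$. In the integrals of cup products below, unless other primitives are indicated, $t_v$ is zero at $S$ and at the split places, and unramified elsewhere.

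\begin{lemma}\label{var}
Let $\rho$ be a lift, let $c,c'\in\C(A)$ and let $z\in\ZZ^1(mp)$.
\begin{enumerate}
\item If $z\in\F^2$, then $D(c\rho,z)-D(\rho,z)=\int c\cup y(z)$. For any $y\in Z^2(\Delta,A')$, the integral $\int c\cup y$ depends only on the class of $y$.
\item We have
\[D((c+c')\rho,z)-D(c\rho,z)-D(c'\rho,z)+D(\rho,z)=\int c\cup c'\cup\zeta(z).\]
\end{enumerate}
\end{lemma}
\begin{proof}
The formula in 1 follows from (\ref{affine}). If $y=dx$, then $c\cup y=-d(c\cup x)$, and $c\cup x$ vanishes at $S$ and at the split places. So $\int c\cup y=0$.

For 2, consider $A^2\rtimes\G$, an extension of $\Delta$ by $A^3$, with its own filtration $\F^j$. Let $a_1,a_2$ be the coordinate cocycles, let $r_i$ be the endomorphism which sets $a_i$ equal to zero, and let $f(a_1,a_2,g)=(a_1+a_2)g\in\G$. Put
\[Q=(1-r_1^*)(1-r_2^*),\qquad z'=Qf^*z-a_1\cup a_2\cup\zeta\in\F^1.\]
On elements $(a_1,a_2,a_0)$ and $(b_1,b_2,b_0)$ of $A^3$, both terms of $z'_\sigma$ have commutator pairing $\zeta_\sigma(a_1,b_2)+\zeta_\sigma(a_2,b_1)$. Both vanish on each of the three factors. Hence $z'_\sigma$ is a coboundary, and by (b) we have $z'=z''+db$ with $z''\in\F^2$ and $b\in\F^1$.

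Now $Qz'=z'$, while $Qz''=0$ by (\ref{affine}). So $z'=d(Qb)$, and $Qb$ vanishes on $\G$ and on $A^3$. The homomorphism $(c,c',\rho)_v$ has image in $\G$ for $v\in S$, and in $A^3$ for split $v$. Therefore the pullback of $z'$ along $(c,c',\rho)$ has integral zero, which is the assertion.
\end{proof}

We recall Poitou--Tate duality. Let $\Sigma\supseteq S$ be finite, and let $\Gamma_\Sigma$ be the largest quotient of $\Gamma$ unramified outside $\Sigma$. Let $H_c^i(A)$ be the group of pairs $(c,(a_v)_{v\in\Sigma})$ with $c\in Z^i(\Gamma_\Sigma,A)$ and $da_v=c_v$, modulo the pairs $(db,(b_v+\text{coboundary}))$. Consider the pairing
\begin{equation}\label{PT}
H^i_c(A)\times H^{3-i}(\Gamma_\Sigma,A')\to\Q/\Z,\qquad ((c,a),y)\mapsto\int(c\cup y,(a_v\cup y_v)),
\end{equation}
with unramified primitives outside $\Sigma$. It is perfect for $i=2$, and it has trivial right kernel for $i=1$. This is the nine-term exact sequence together with the duality of Tate--Shafarevich groups; see \cite[Theorem I.4.10]{Mi} and the explicit description of the pairing in \cite[I.4]{Mi}.

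\begin{lemma}\label{lin}
There is a lift $\rho$ such that $D(\rho,z)=0$ for all $z\in\ZZ^2(mp)$.
\end{lemma}
\begin{proof}
Let $F_1/F$ be the maximal elementary abelian $p$-extension unramified outside $S$. Choose a finite set $T$ of split places such that the decomposition groups above $T$ generate $\gal(F_1/F)$, and put $\Sigma=S\cup T$. Then:
\begin{enumerate}
\item[$(*)$] if $x\in C^1(\Gamma_\Sigma,A')$, $dx$ is inflated from $\Delta$, and $x_v=0$ for $v\in T$, then $x$ is inflated from $\Delta$.
\end{enumerate}
Indeed, the restriction of $x$ to $\gal(\bar k/F)$ is an equivariant homomorphism. It kills all decomposition groups above $T$, so it factors through $\gal(F_1/F)$ and is zero.

We first construct a lift. Choose representatives $\hat\sigma\in\G$ of the elements $\sigma\in\Delta$, with $\hat1=1$, and write $g=\alpha(g)\hat\sigma$ for $g$ above $\sigma$. Then $e=d\alpha$ is inflated from $Z^2(\Delta,A)$. Consider the element $(\pi^*e,(\alpha_v))$ of $H^2_c(A)$, where $\alpha_v=s_v^*\alpha$ on $S$ and $\alpha_v=0$ on $T$. Its pairing with $x\in Z^1(\Delta,A')$ is $\int_\pi\delta(\alpha\cup x)=0$. By $(*)$ and local duality, we can replace the $\alpha_v$, $v\in T$, by homomorphisms so that it pairs to zero with all of $H^1(\Gamma_\Sigma,A')$. By (\ref{PT}), we then have $\pi^*e=d\alpha'$ on $\Gamma_\Sigma$, with each $\alpha'_v-\alpha_v$ a coboundary. Thus $\rho(g)=\alpha'(g)\widehat{\pi(g)}$ is a homomorphism on $\Gamma$ whose restriction to $\Gamma_v$ is $A$-conjugate to $s_v$ for $v\in S$. Suitable values $\rho(e_v)\in A$ make it a lift.

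By (c) and (\ref{Ddb}), the character $D(\rho,\cdot)$ of $\ZZ^2(mp)$ factors through the map $z\mapsto[y(z)]\in H^2(\Delta,A')$. By Lemma \ref{var}, it suffices to show that every character of $H^2(\Delta,A')$ has the form $y\mapsto\int c\cup y$ with $c\in\C(A)$. Equivalently, for each $y$ with nonzero class we must find $c$ with $\int c\cup y\ne0$.

Suppose that $y$ has nonzero class on $\Gamma_\Sigma$. Choose $(c,(a_v))\in H^1_c(A)$ pairing nontrivially with it. Extend $c$ to $\Pi$ by $c(e_v)=a_v$ for $v\in\Sigma$ and $c(e_v)=0$ otherwise. Then $c_v=0$ for $v\in\Sigma$. Let $du=c\cup y$, and write $g'=e_vge_v^{-1}$. The alternating sum of the values of $du$ at
\[(e_v,g_1,g_2),\qquad(g_1',e_v,g_2),\qquad(g_1',g_2',e_v)\]
shows that $u|_{\Gamma_v}-u_v$ differs from $a_v\cup y_v$ by a coboundary. So $\int c\cup y$ is the value of the pairing (\ref{PT}), which is nonzero.

Suppose instead that $y=dx$ on $\Gamma_\Sigma$. By $(*)$, the family of homomorphisms $(x_v)_{v\in T}$ does not come from $H^1(\Gamma_\Sigma,A')$. Hence some family in $\prod_{v\in T}\Hom(\Gamma_v,A)$ is orthogonal to $H^1(\Gamma_\Sigma,A')$ but not to $(x_v)$. By (\ref{PT}) it comes from a cocycle $c$ on $\Gamma_\Sigma$ whose class is locally trivial on $S$. Extend $c$ to an element of $\C(A)$. Then $\int c\cup y=\sum_{v\in T}\inv_v(c_v\cup x_v)\neq0$.
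\end{proof}

At a split place $v$, choose a Frobenius element $\varphi_v$ and a generator $\tau_v$ of tame inertia. Since $\mu_{p^2}\subset k_v$, the cup product on the plane $\Hom(\Gamma_v,\Fp)$ is alternating and nondegenerate. We can therefore normalize $\tau_v$ so that
\begin{equation}\label{symbol}
\inv_v\,\eta(\alpha\cup\alpha')=\eta(\alpha(\tau_v),\alpha'(\varphi_v))-\eta(\alpha(\varphi_v),\alpha'(\tau_v))
\end{equation}
for all homomorphisms $\alpha,\alpha'$ from $\Gamma_v$ to $\Fp$-vector spaces and all bilinear maps $\eta$ with values in $\mu_p$. Let $P=\Fp[\Delta]$. For $\gamma\in\C(P)$ and $a\in A$ we have $\gamma a\in\C(A)$.

\begin{lemma}\label{aux}
Let $\rho$ be a lift and let $T$ be the set of split places at which it ramifies. There are $a_1,\dots,a_r\in A$ such that every element of $A\times A$ is of the form $(a_i,a_j)$ with $i<j$, and such that the following holds. For each family $\lambda=(\lambda_{ij})_{i<j}$ in $P$ one can choose distinct split places $w_1,\dots,w_r\notin T$ and cocycles $\gamma_1,\dots,\gamma_r\in\C(P)$ so that:
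\begin{enumerate}
\item $\gamma_i$ is unramified outside $T\cup\{w_i\}$, $\gamma_i(\tau_{w_i})=1$, and $\gamma_i(\varphi_{w_j})=\lambda_{ij}$ for $i<j$;
\item the lift $\rho_\lambda=(\sum_i\gamma_ia_i)\rho$ is unramified at $T$;
\item the restrictions $(\gamma_i)_v$ for $v\in T$, the values $\gamma_i(\varphi_{w_i})$ and $\rho(\varphi_{w_i})$, and the characters $D((\gamma_ia_i)\rho,\cdot)$ of $\ZZ^1(m)$ are independent of $\lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take one index for each $v\in T$, followed by two consecutive lists of indices, each enumerating $A$. If $i$ corresponds to $v\in T$, let $\mathfrak A_i$ be a prime of $F$ above $v$. Otherwise let $\mathfrak A_i=\oo_F$.

Consider the split places $w\notin T$ lying below a prime $\mathfrak Q$ such that $\mathfrak Q\mathfrak A_i=(x)$, with $x$ a $p$-th power at all places above $S$. This holds for all $\mathfrak Q$ in a suitable ray class, so these places form a set $X_i$ of positive upper Dirichlet density. Through $H^1(\Gamma,P)\cong F^\times/F^{\times p}$, the element $x$ gives a cocycle $\gamma_{i,w}\in\C(P)$. It ramifies only at $w$, and at $v$ if $i$ corresponds to $v$. At these places its value on the generator of inertia lies in $\Fp^\times\Delta$. After multiplication on the right by a unit of $P$ we have $\gamma_{i,w}(\tau_w)=1$.

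In any finite partition of $X_i$, one part has positive upper density. So we may assume that the restrictions of $\gamma_{i,w}$ at $T$ do not depend on $w\in X_i$. If $i$ corresponds to $v\in T$, define $a_i$ by $\gamma_{i,w}(\tau_v)a_i=-\rho(\tau_v)$. For the other indices, let $a_i$ be the element of $A$ being enumerated. Shrinking $X_i$ again, we make all the data in 3 independent of $w\in X_i$. Only the conditions $\gamma_i(\varphi_{w_j})=\lambda_{ij}$ remain to be arranged.

The restriction of $\gamma_{1,w}$ to $\gal(\bar k/F)$ cuts out an extension of $F$ with group $P$, generated by the inertia groups above $w$. These extensions, for $w\in X_1$, are therefore linearly disjoint. Fix $j>1$. We claim that, for all but finitely many $w\in X_1$, the set
\[\{w'\in X_j\setminus\{w\}:\ \gamma_{1,w}(\varphi_{w'})=\lambda_{1j}\}\]
has positive upper density. Suppose that $l$ places $w$ fail, and apply the Chebotarev theorem to the primes of $F$ determined by the groups $\Gamma_{w'}$. It bounds the upper density of $X_j$ by $(1-1/\#P)^l$, so $l$ is bounded.

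Choose $w_1$ which works for all $j>1$, and replace each $X_j$ by the set above. Then choose $w_2,\dots,w_r$ in the same way, and put $\gamma_i=\gamma_{i,w_i}$.
\end{proof}

If $\rho$ is a solution, we extend the definition (\ref{defD}) to all $\omega=(z,t)\in Z(\G,m)$ for which $z$ is a coboundary on every cyclic subgroup of $A$. At a split place $v$ we take for $t_v$ the pullback of a primitive of $z$ on $\rho_v(\Gamma_v)$. By Lemma \ref{cyc} the choice of primitive is irrelevant; this requires only that $mp$ be admissible. The two definitions agree for $z\in\F^1$, and $\langle\rho,\delta b\rangle=0$ for every $b$.

\begin{proposition}\label{quad}
There is a solution $\rho$ such that $\langle\rho,\omega\rangle=\xi(\omega)$ for every $\omega=(z,t)\in Z(\G,m)$ for which $z|_A$ is a coboundary.
\end{proposition}
\begin{proof}
Apply Lemma \ref{aux} to the lift $\rho$ of Lemma \ref{lin}. Since $H^2(\Delta,\Hom(P,\mu_p))=0$, the first part of the proof of Lemma \ref{var} gives $\int\gamma_ia_i\cup y=0$ for all $y\in Z^2(\Delta,A')$. Hence
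\begin{equation}\label{still}
D(\rho_\lambda,z)=0\quad\text{for all $\lambda$ and all $z\in\ZZ^2(mp)$.}
\end{equation}
Outside $S$, the lift $\rho_\lambda$ can ramify only at the $w_j$, and $\rho_\lambda(\tau_{w_j})=a_j$. So, by (a), it is enough to find a zero of the map
\[L(\lambda)=\big((\rho_\lambda(\varphi_{w_j}))_j,\ D(\rho_\lambda,\cdot)\big)\in\prod_jA/\langle a_j\rangle\times\Hom(\ZZ^1(m),\Q/\Z).\]

We first show that $L$ is affine. We write $\const$ for a quantity independent of $\lambda$, and put $\lambda_{ji}=\gamma_j(\varphi_{w_i})$ for $i<j$. For $\eta\in\Hom(P\otimes P,\mu_p)$, the cochain $\gamma_i\cup\gamma_j\cup\eta$ is a primitive of $\gamma_i\cup\gamma_j\cup d\eta$. So (\ref{symbol}) gives
\begin{equation}\label{link}
\int\gamma_i\cup\gamma_j\cup d\eta=\eta(\lambda_{ij},1)-\eta(1,\lambda_{ji})+\const,
\end{equation}
where the constant comes from the places of $T$.

For $\Delta$-invariant $\eta$ the left side is zero. The linear form $\eta(1,\cdot)$ of an invariant $\eta$ can be prescribed arbitrarily, and $\eta(\sigma,1)=\kappa(\sigma)\eta(1,\sigma^{-1})$, where $\kappa$ is the cyclotomic character modulo $p$. Hence $\lambda_{ji}=\lambda_{ij}^*+\const$, where $*$ is the linear map with $\sigma^*=\kappa(\sigma)\sigma^{-1}$. Thus
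\begin{equation}\label{frob}
\rho_\lambda(\varphi_{w_j})=\const+\sum_{i<j}\lambda_{ij}a_i+\sum_{i>j}\lambda_{ji}^*a_i.
\end{equation}

Next let $z\in\ZZ^1(m)$, and pull $\zeta=\zeta(z)$ back along the maps $P\to A$ given by $a_i$ and $a_j$. The module $\Hom(P\otimes P,\mu_p)$ is free, so the pullback is a coboundary $d\eta$. Subtracting an invariant form, we may assume $\eta(1,\cdot)=0$. Then $\eta(\sigma,1)=-\zeta_\sigma(\sigma a_i,a_j)$. Write $\lambda_{ij}=\sum_\sigma\lambda_{ij}(\sigma)\sigma$. By Lemma \ref{var}, condition 3 of Lemma \ref{aux} and (\ref{link}),
\begin{equation}\label{Dlam}
D(\rho_\lambda,z)=\const-\sum_{i<j}\sum_{\sigma\in\Delta}\lambda_{ij}(\sigma)\,\zeta_\sigma(\sigma a_i,a_j).
\end{equation}

So $L$ is affine, and it suffices to show that a character which is constant on its image is zero there. Suppose therefore that
\begin{equation}\label{char}
\sum_j\chi_j(\rho_\lambda(\varphi_{w_j}))+D(\rho_\lambda,z)
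\end{equation}
is independent of $\lambda$, where $\chi_j\in A'$, $\chi_j(a_j)=0$ and $z\in\ZZ^1(m)$. As $\zeta_1=0$, the coefficient of $\lambda_{ij}(1)$ is $\chi_j(a_i)+\chi_i(a_j)$. This sum is thus zero for all $i,j$, including $i=j$. Since the $a_i$ exhaust $A$, there is an alternating bilinear form $\phi$ on $A$ with $\chi_j=\phi(a_j,\cdot)$.

The form $\phi$ is the commutator pairing of a bilinear $2$-cocycle on $A$. By (a), choose $b\in C^2(\G,\mu_m)$ with $db\in\F^1$ and with $b|_A$ in the class of this cocycle. By (\ref{Ddb}) and (\ref{symbol}), the expression (\ref{char}) equals $D(\rho_\lambda,z')$, where $z'=z-db$. As it is constant, (\ref{Dlam}) gives $\zeta(z')=0$. So the cocycles $z'_\sigma$ are symmetric. They become coboundaries with coefficients in $\mu_{mp}$, because the map $\mathrm{Ext}(A,\mu_m)\to\mathrm{Ext}(A,\mu_{mp})$ is zero. By (b), $z'=z''+db'$ with $z''\in\ZZ^2(mp)$ and $b'\in\F^1$. Now (\ref{Ddb}) and (\ref{still}) give $D(\rho_\lambda,z')=0$.
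\end{proof}

The next step adapts the triple variation argument of \cite{De}. For a $3$-cocycle $z$ on an abelian group, with trivial coefficients, let $z(a\wedge b\wedge c)$ be the alternating sum of its values on the six permutations of $(a,b,c)$. This is its value on the Pontryagin product of $a$, $b$ and $c$.

\begin{proposition}\label{cubic}
Consider a problem whose kernel $A$ is an elementary abelian $p$-group. Let $m\geq1$ be such that $mp^2$ is admissible, and let $\xi$ be a formal solution of level $mp^2$. Then there is a solution $\rho$ such that $\langle\rho,\omega\rangle=\xi(\omega)$ for every $\omega=(z,t)\in Z(\G,m)$ for which $z$ is a coboundary on each cyclic subgroup of $A$.
\end{proposition}
\begin{proof}
Let $\ZZ$ be the finite group of cocycles $z$ occurring in such pairs. Let $Y$ be the subgroup of its dual generated by the characters $z\mapsto z(a\wedge b\wedge c)$, with $a,b,c\in A$.

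If $z\in\ZZ$ is killed by $Y$, then $z|_A$ is a coboundary with coefficients in $\mu_{mp}$. To see this, note that by the K\"unneth formula $H_3(A,\Z)$ is generated by the triple products and the homology of the subgroups of rank at most $2$. For a group of rank $2$, the dual $H^4(\cdot,\Z)$ of $H_3(\cdot,\Z)$ has order $p^3$. It consists of the quadratic forms in two generators of $H^2(\cdot,\Z)$, and these are distinguished by their restrictions to cyclic subgroups. So $z$ vanishes on $H_3(A,\Z)$. Its class then lies in $\mathrm{Ext}(H_2(A,\Z),\mu_m)$, which maps to zero when $\mu_m$ is enlarged to $\mu_{mp}$.

Choose $r$ with $(\#Y)^{3r^2}(\#Y-1)^{r^3}<(\#Y)^{r^3}$, and disjoint sets $I_1,I_2,I_3$ of size $r$. By counting, there is a function $h:I_1\times I_2\times I_3\to Y$ such that every function
\begin{equation}\label{smith}
h(i,j,l)+h_1(j,l)+h_2(i,l)+h_3(i,j),
\end{equation}
with $Y$-valued $h_1,h_2,h_3$, has a zero. Put
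\[\G_1=A^{I_1\cup I_2}\rtimes\G,\qquad\G_2=A^{I_3}\rtimes\G_1,\]
with actions through $\Delta$. Write each $h(i,j,l)$ as a sum of terms $a\wedge b\wedge c$, and place $a,b,c$ in the coordinates $i,j,l$ respectively. The sum over all $(i,j,l)$ is a $3$-cycle $\Theta$ of $A^{I_1\cup I_2\cup I_3}$.

We apply Proposition \ref{quad} twice, with $mp$ in place of $m$. The first problem is $\G_1\to\Delta$, with the given local maps $s_v:\Gamma_v\to\G\subseteq\G_1$ and the formal solution $\xi_1(\omega)=\xi(\omega|_\G)$. Let $\rho_1$ be the resulting solution, and let $S_1$ be the union of $S$ and the set of places where $\rho_1$ ramifies. The second problem is $\G_2\to\G_1$ over $\rho_1$, with local maps $(\rho_1)_v:\Gamma_v\to\G_1\subseteq\G_2$ for $v\in S_1$. For it we take
\[\xi_2(z,t)=\int_{\rho_1}(z|_{\G_1},t)+z(\Theta).\]
This is a formal solution, since $z(\Theta)=0$ when $z$ is a coboundary or is inflated from $\G_1$. Let $\rho_2$ be the resulting solution.

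For $I\subseteq I_1\cup I_2\cup I_3$, define $f_I:\G_2\to\G$ by $f_I((a_i),g)=(\sum_{i\in I}a_i)g$. Each $\rho_I=f_I\rho_2$ is a solution of the original problem. Let $D_I$ be the character $D(\rho_I,\cdot)$ of $\ZZ$. Given $\omega=(z,t)$ with $z\in\ZZ$, fix a primitive of $z$ on each cyclic subgroup of $A$. Use these at $S_1\setminus S$ to complete $(f_I^*z,t)$ to a pair $\omega_I$ for the second problem. Then $\langle\rho_I,\omega\rangle=\langle\rho_2,\omega_I\rangle$.

If $z$ is killed by $Y$, then $f_I^*z$ is a coboundary on $\ker(\G_2\to\Delta)$ with coefficients in $\mu_{mp}$. By the choice of $\rho_2$ and $\rho_1$,
\[\langle\rho_2,\omega_I\rangle=\xi_2(\omega_I)=\langle\rho_1,(f_I^*z|_{\G_1},t)\rangle=\xi(\omega).\]
Therefore $D_I\in Y$ for every $I$.

Now let $z\in\ZZ$ be arbitrary, let $I=\{i,j,l\}$ with $(i,j,l)\in I_1\times I_2\times I_3$, and put
\[\omega'=(z',t')=\sum_{J\subseteq I}(-1)^{3-\#J}\omega_J.\]
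The terms $J$ and $J\cup\{i\}$ cancel on $A^{I_3}$, so $z'$ vanishes there and $\langle\rho_2,\omega'\rangle=\xi_2(\omega')$. The terms $J$ and $J\cup\{l\}$ cancel on $\G_1$, local primitives included, so $\xi_2(\omega')=z'(\Theta)$. Finally, $f_J^*z$ vanishes on a term of $\Theta$ unless all three of its coordinates lie in $J$. We conclude that
\[\sum_{J\subseteq I}(-1)^{3-\#J}D_J=h(i,j,l).\]
Thus $(i,j,l)\mapsto D_{\{i,j,l\}}$ has the form (\ref{smith}), and some $D_I$ is zero.
\end{proof}

\begin{theorem}\label{embed}
Consider a problem whose kernel $N$ is solvable of order $n$, and suppose that $n^3$ is admissible. It has a solution if and only if it has a formal solution of level $n^2$.
\end{theorem}
\begin{proof}
One direction is Proposition \ref{necessary}. For the other we use induction on $n$, the case $n=1$ being trivial. Let $\xi$ be a formal solution. Choose $N'\subset N$, normal in $\G$, such that $A=N/N'$ is a nontrivial elementary abelian $p$-group. Put $\bar\G=\G/N'$ and $m=(\#N')^2$. As $mp^2$ divides $n^2$, the restriction of $\xi$ to the pairs inflated from $\bar\G$ gives a formal solution of level $mp^2$ for $\bar\G\to\Delta$. Let $\bar\rho$ be the solution provided by Proposition \ref{cubic}.

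For each $v\notin S$ we choose $s_v:\Gamma_v\to\G$ lifting $\bar\rho_v$, unramified whenever $\bar\rho_v$ is. At a split place we take $s_v=g^{\psi}$, with $g\in N$ and $\psi$ a homomorphism from $\Gamma_v$ to $C=\Z/np\Z$. This is possible by Kummer theory, since $\bar\rho_v$ has cyclic image and $\mu_{np}\subset k_v$.

Let $\mathcal B$ be the finite group of $b\in C^2(\G,\mu_m)$ such that $db$ is inflated from a cocycle $z_b$ on $\bar\G$. Define a character of $\mathcal B$ by
\[\Phi(b)=\int\big(\bar\rho^*z_b,(s_v^*b)_v\big).\]
Let $\mathcal B_0$ consist of the $b$ for which $z_b$ is a coboundary on every cyclic subgroup of $A$. For $b\in\mathcal B_0$, Lemma \ref{cyc} (note that $mnp$ divides $n^3$) and the choice of $\bar\rho$ give
\[\Phi(b)=\langle\bar\rho,(z_b,(s_v^*b)_{v\in S})\rangle=\xi(\delta b)=0.\]

We now alter finitely many $s_v$ so that $\Phi$ becomes zero. If $p\nmid m$, then $\mathcal B=\mathcal B_0$. So suppose that $p\mid m$, and identify $\Fp$ with $\mu_p\subseteq\mu_m$. By the Chebotarev theorem, there is a finite set $T$ of split places, unramified for $\bar\rho$, such that the groups $\bar\rho_v(\Gamma_v)$ represent the conjugacy classes of subgroups of order $p$ of $A$.

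Fix $v\in T$, with $s_v=g^\psi$, and let $a\in A$ be the image of $g$. Let $x,y:C\to\Fp$ be the units digit and the next digit in base $p$. The cocycle $d(x\cup y)$ is inflated from a generator of $H^3(\langle a\rangle,\mu_m)\cong\Fp$. Let the class of $z_b$ on $\langle a\rangle$ be $j_v(b)$ times this generator. The pullback of $b$ to $C$ is then the sum of $j_v(b)\,x\cup y$, a cochain inflated from $\langle a\rangle$, and a cocycle.

Replace $\psi$ by $\psi+p\psi'$, where $\psi':\Gamma_v\to C$ is any homomorphism. The new $s_v$ still lifts $\bar\rho_v$ and has cyclic image. The function $x\psi$ is unchanged, and $y\psi$ increases by $x\psi'$. By Lemma \ref{cyc}, $\Phi(b)$ changes by
\[j_v(b)\,\inv_v(x\psi\cup x\psi').\]
By local duality, the invariant can be any element of $\frac1p\Z/\Z$. Since $\mathcal B_0=\bigcap_{v\in T}\ker j_v$, the character $\Phi$ is a linear combination of the $j_v/p$. We can thus arrange that $\Phi=0$.

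Let $S'$ be the union of $S$ and the set of places where $s_v$ ramifies. Consider the problem $\G\to\bar\G$ over $\bar\rho$, with local maps $s_v$ for $v\in S'$. The equality $\Phi=0$ is condition (\ref{unob}) for this problem at level $(\#N')^2$. By induction it has a solution. The places of $S'\setminus S$ are split, and $s_v$ has cyclic image there. The inertia groups above the split places generate both $N'$ and $N/N'$. So we have a solution of the original problem.
\end{proof}

Let $G$ be a solvable group of order $n$. Let $F/k$ be a finite Galois extension containing $\mu_{n^3}$, with group $\Delta$, and let $\pi:\Gamma\to\Delta$ be the natural map. Let $S_0$ be the set of places which divide $n\infty$ or ramify in $F$. Put
\[B=\ker\big(H^2(G\times\Delta,\mu_{n^2})\to H^2(\Delta,\mu_{n^2})\big).\]
For $\beta\in B$ and $s_v:\Gamma_v\to G$, write $\beta(s_v)=\inv_v(s_v,\pi_v)^*\beta$.

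\begin{corollary}\label{grunwald}
Let $S\supseteq S_0$ be finite, and let $s_v:\Gamma_v\to G$, for $v\in S$, satisfy
\begin{equation}\label{recip}\sum_{v\in S}\beta(s_v)=0\quad\text{for all }\beta\in B.\end{equation}
Then there is a surjection $\rho:\Gamma\to G$ whose restriction to $\Gamma_v$ is conjugate to $s_v$ for $v\in S$, and whose ramified places outside $S$ split completely in $F$ and have cyclic decomposition groups. The corresponding field has no nontrivial unramified subextension.
\end{corollary}
\begin{proof}
Take $\G=G\times\Delta$. If $db$ is inflated from $\Delta$, then $b-b|_\Delta$ is a cocycle with class $\beta\in B$, and $\int_\pi\delta b=\sum_{v\in S}\beta(s_v)$. So (\ref{unob}) holds and Theorem \ref{embed} applies.
\end{proof}

By reciprocity, (\ref{recip}) holds for the restrictions of any homomorphism $\Gamma\to G$ which is unramified outside $S$.

\section{Groups of odd order}\label{secodd}

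We keep the notation of Corollary \ref{grunwald}. A class $\beta\in B$ corresponds to an extension $\tilde G\rtimes\Delta$ of $G\times\Delta$. Here $\tilde G$ is a central extension of $G$ by $\mu_{n^2}$, and the action of $\Delta$ on it is trivial on $G$ and the natural one on $\mu_{n^2}$ (compare \cite{LS}).

Let $v$ be a finite place with prime ideal $\p_v$ of norm $q$. The tame quotient of $\Gamma_v$ has generators $\tau_v,\varphi_v$ with $\varphi_v\tau_v\varphi_v^{-1}=\tau_v^q$. A tame $s_v:\Gamma_v\to G$ is given by their images $(\tau,\sigma)$. Suppose that $v\notin S_0$. The Hochschild--Serre spectral sequence for inertia identifies $H^2(\Gamma_v,\mu_{n^2})$ with $\mu_{n^2}$, by measuring the failure of the tame relation on lifts of the generators. Replacing $\tau_v$ by another generator rescales this isomorphism. So we can normalize $\tau_v$, independently of $\beta$ and $s_v$, in such a way that
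\begin{equation}\label{tame}
\beta(s_v)=\tilde\sigma\,\varphi_v(\tilde\tau)\,\tilde\sigma^{-1}\tilde\tau^{-q},
\end{equation}
where $\tilde\tau,\tilde\sigma\in\tilde G$ are lifts of $\tau,\sigma$.

\begin{lemma}\label{clone}
\begin{enumerate}
\item Let $\tau\in G$ and $x\in W(k,E_\tau)$. There are $v\notin S_0$ with $\p_v\in x$ and $s_v:\Gamma_v\to G$ with $s_v(\tau_v)=\tau$.
\item Let $v\notin S_0$, let $s_v$ be given by $(\tau,\sigma)$ and let $j\in\Z$. At every place $v'\notin S_0$ with the same Frobenius class in $\Delta$, there is $s_{v'}$ with inertia image $\langle\tau^j\rangle$ such that $\beta(s_{v'})=j\beta(s_v)$ for all $\beta\in B$.
\end{enumerate}
\end{lemma}
\begin{proof}
Every ideal class of $E_\tau$ contains infinitely many primes of degree one. So $x$ contains a prime $\p_v$, with $v\notin S_0$, which splits in $E_\tau$. Then $\tau^q$ is conjugate to $\tau$, and this proves 1.

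In 2, we may choose the decomposition group at $v'$ so that $\varphi_{v'}$ and $\varphi_v$ have the same image in $\Delta$. The norms of the two places are congruent modulo $n^3=\#\tilde G$. Take $s_{v'}$ given by $(\tau^j,\sigma)$. Since $\mu_{n^2}$ is central in $\tilde G$, the right side of (\ref{tame}) is multiplied by $j$.
\end{proof}

Suppose now that the $2$-Sylow subgroups of $G$ are trivial or noncyclic. Then every $i(\tau)$ is even. The Steinitz class of a tame $G$-extension is the class of the square root of its discriminant \cite[Theorem 2.1]{Co}, to which a prime $\p$ with inertia group $\langle\tau\rangle$ contributes $\p^{i(\tau)/2}$.

We take $F=H(\mu_{n^3})$, where $H$ is the Hilbert class field of $k$. Let $\hat B$ be the dual of $B$. We write $\cl(k)\times\hat B$ multiplicatively and regard $\cl(k)$ as a subgroup. To a tame $s_v$ with inertia image $\langle\tau\rangle$ we attach
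\[[s_v]=\big([\p_v]^{i(\tau)/2},\ \beta\mapsto\beta(s_v)\big)\in\cl(k)\times\hat B.\]
At an archimedean place every $s_v$ counts as tame, and the first component is $1$. Let $\Lambda$ be the subgroup generated by all the $[s_v]$ with $v\notin S_0$, and put $R^\circ=\Lambda\cap\cl(k)$.

\begin{proposition}\label{crit}
Let $G$ be solvable with trivial or noncyclic $2$-Sylow subgroups. Let $S\supseteq S_0$ be finite and let $s_v$, $v\in S$, be tame. A class $x\in\cl(k)$ is the Steinitz class of a tame $G$-extension with local behaviour $s_v$ on $S$ if and only if
\[x\in\Lambda\prod_{v\in S}[s_v].\]
The extension can be chosen without nontrivial unramified subextensions. Moreover
\[\V(k,G)\subseteq R^\circ\subseteq\rt(k,G)=R^\circ\cdot\rt(k,G).\]
\end{proposition}
\begin{proof}
If $\rho:\Gamma\to G$ defines a tame extension $K/k$, then $\prod_v[\rho_v]=\st(K/k)$ by reciprocity. So the condition is necessary.

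Conversely, by Lemma \ref{clone} with $j=1$, each generator of the finite group $\Lambda$ occurs at infinitely many places. We can therefore enlarge $S$ and the family $(s_v)$ so that $\prod_{v\in S}[s_v]=x$. Then (\ref{recip}) holds. The extension given by Corollary \ref{grunwald} is tame. Its ramified primes outside $S$ split in $H$, so they are principal. Hence its Steinitz class is $x$.

The relations between $R^\circ$ and $\rt(k,G)$ follow at once. Finally, let $x\in W(k,E_\tau)$. By Lemma \ref{clone} there is $f\in\hat B$ such that
\begin{equation}\label{uj}
u_j=(x^{i(\tau)/2},jf)\in\Lambda\quad\text{for every $j$ prime to $o(\tau)$.}
\end{equation}
So $x^{i(\tau)}=u_1u_{-1}\in R^\circ$.
\end{proof}

\begin{theorem}\label{odd}
Every group $G$ of odd order is very good. In particular, for every number field $k$,
\[\rt(k,G)=\W(k,G).\]
\end{theorem}
\begin{proof}
The group $G$ is solvable by the Feit--Thompson theorem \cite{FT}. Let $x\in W(k,E_\tau)$. As $o(\tau)$ is odd, (\ref{uj}) gives $x^{i(\tau)/2}=u_1^2u_2^{-1}\in R^\circ$. So $\W(k,G)\subseteq R^\circ$. Apply Proposition \ref{crit} with all the $s_v$ trivial and with $S$ containing the primes which divide the discriminant of $k(\mu_s)/\Q$. Every class of $\W(k,G)$ is then realized by an extension satisfying $P(s)$. The opposite inclusion is (\ref{upper}).
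\end{proof}

\section{Solvable groups of even order}\label{seceven}

Let $G$ be solvable of even order $n$, with $2$-Sylow subgroups of order $2^a$ and exponent $2^h$. Define a function $\epsilon:G\to\Z/2\Z$ by
\[\epsilon(\tau)=1\iff 2^h\mid o(\tau).\]
We regard characters of $\cl(k)$ as characters of $\Gamma$, with values in $\Q/\Z$. Let $U$ be the group of those which factor through $\gal(k(\mu_{2^\infty})/k)$.

We begin with noncyclic $2$-Sylow subgroups, so that $h<a$, and use the notation of Proposition \ref{crit}. We know that $\rt(k,G)$ contains $R^\circ$ and is a union of cosets of it. We shall prove that $R^\circ$ has index at most $2$ in the group generated by $\rt(k,G)$.

For a character $\chi$ of $\cl(k)$ of $2$-power order, put $\theta_\chi=(n/2^{h+1})\chi$. Then
\begin{equation}\label{theta}
\frac{i(\tau)}2\chi=c_\tau\theta_\chi,\qquad c_\tau=\frac{2^h(o(\tau)-1)}{o(\tau)}\in\Z_2,\qquad c_\tau\equiv\epsilon(\tau)\pmod 2.
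\end{equation}
Call \emph{relation} a character $\Psi=(\chi,-\beta)$ of $\cl(k)\times\hat B$ which has $2$-power order and is trivial on $\Lambda$. For such $\beta$ we take $\tilde G$ to be an extension of $G$ by $\mu_{2^{2a}}$.

\begin{lemma}\label{action}
Let $(\chi,-\beta)$ be a relation and let $\gamma\in\Gamma$ fix $\mu_{2^{3a}}$. Then $2\theta_\chi(\gamma)=0$, and
\[\gamma(\tilde g)\tilde g^{-1}=\epsilon(g)\theta_\chi(\gamma)\quad\text{for all }g\in G.\]
Consequently $2\theta_\chi\in U$, and $\theta_\chi\in U$ if $\epsilon$ is not a homomorphism.
\end{lemma}
\begin{proof}
The map $f(g)=\gamma(\tilde g)\tilde g^{-1}$ is a homomorphism $G\to\mu_{2^{2a}}$. Choose $v\notin S_0$, and a decomposition group, such that $\varphi_v$ and $\gamma$ agree on $F$. Then $q\equiv1\pmod{2^{3a}}$. For $\tau$ of $2$-power order, the pair $(\tau,1)$ defines some $s_v$, and $\tilde\tau^q=\tilde\tau$. By (\ref{tame}) and (\ref{theta}),
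\[f(\tau)=\beta(s_v)=c_\tau\theta_\chi(\gamma).\]
Comparing $\tau$ and $\tau^{-1}$, for $\tau$ of order $2^h$, we get $2\theta_\chi(\gamma)=0$. The formula follows for elements of $2$-power order. It then holds for all $g$, since both sides depend only on the $2$-part of $g$. If $\theta_\chi(\gamma)\ne0$, it shows that $\epsilon$ is a homomorphism.
\end{proof}

To a tame $s_v:\Gamma_v\to G$ we attach a simpler homomorphism $s'_v$. If $v$ is archimedean, $s'_v=s_v$. If $v$ is finite and $v\nmid2$, then $s'_v$ is trivial. If $v\mid2$, then $s'_v$ is unramified and sends $\varphi_v$ to the $2$-part of $s_v(\varphi_v)$.

\begin{lemma}\label{bad}
Let $\Psi=(\chi,-\beta)$ be a relation and let $s_v$ be tame. Then $\Psi[s_v]=\Psi[s'_v]$. If $k(\sqrt{-1})/k$ is unramified at all places, the archimedean ones included, then this value is zero.
\end{lemma}
\begin{proof}
The archimedean case is clear, since the last hypothesis excludes real places.

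Let $v$ be finite with $v\nmid2$, and let $s_v$ be given by $(\tau,\sigma)$. By Lemma \ref{action}, $\Gamma$ acts on $\tilde G$ through $\gal(H(\mu_{2^{3a}})/k)$. This action is unramified at $v$, and the coefficients have order prime to $v$. So (\ref{tame}) holds for $\beta$ at $v$, even if $v\in S_0$. The abelian extension $H(\mu_{2^{3a}o(\tau)})/k$ is unramified at $v$. Choose $v'\notin S_0$ with the same Frobenius element in it. Then $(\tau,\sigma)$ defines some $s_{v'}$, and (\ref{tame}) gives $\Psi[s_v]=\Psi[s_{v'}]=0$.

Let $v\mid2$. An involution shows that $\cl(k)^{n/2}\subseteq\V(k,G)\subseteq\Lambda$, so $2^a\chi=0$. The inertia image $\langle\tau\rangle$ of $s_v$ has odd order, so $2^a$ divides $i(\tau)/2$ and $\Psi[s_v]=-\beta(s_v)$. The maps $s_v$ and $s'_v$ agree on a pro-$2$ Sylow subgroup of $\Gamma_v$, hence on an open subgroup of odd index. Therefore $\beta(s_v)=\beta(s'_v)$.

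Suppose moreover that $v$ is unramified in $k(\sqrt{-1})$. Let $\tilde G_\infty$ be the pushout of $\tilde G$ along $\mu_{2^{2a}}\subset\mu_{2^\infty}$. By Lemma \ref{action}, the inertia group $I_v$ acts on it through the cyclotomic character. The image of $I_v$ under this character is an infinite subgroup of $1+4\Z_2$. It has a topological generator $\gamma$, and $\gamma-1$ is surjective on $\mu_{2^\infty}$. So every element of $G$ has a lift fixed by $I_v$. Thus $\tilde G_\infty^{I_v}$ is a finite central extension of $G$ with unramified action, whose pushout is $\tilde G_\infty$. As $s'_v$ is unramified, $\beta(s'_v)$ is the invariant of a class inflated from $\hat\Z$, and it vanishes.
\end{proof}

\begin{lemma}\label{quadratic}
Suppose that $\epsilon$ is a homomorphism. If $\chi$ has $2$-power order and $2\theta_\chi=0$, then $\chi$ vanishes on $\rt(k,G)$.
\end{lemma}
\begin{proof}
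Let $K/k$ be a tame $G$-extension and let $K_\epsilon$ be the quadratic subextension defined by $\epsilon$. By (\ref{theta}), $\chi(\st(K/k))$ is the sum of $\theta_\chi(\p)$ over the primes ramified in $K_\epsilon$. Their product is the discriminant of $K_\epsilon/k$, whose class is $\st(K_\epsilon/k)^2$.
\end{proof}

\begin{proposition}\label{noncyclic}
If the $2$-Sylow subgroups of $G$ are noncyclic, then $\rt(k,G)$ is a group containing $R^\circ$ with index at most $2$. For every $s$, each of its classes is realized by an extension satisfying $P(s)$.
\end{proposition}
\begin{proof}
Let $R$ be the group generated by $\rt(k,G)$. By (\ref{upper}) and Proposition \ref{crit}, we have $R^2\subseteq R^\circ$. Let $X$ be the group of characters of $\cl(k)/R^\circ$ of $2$-power order. Restriction maps $X$ onto the dual of $R/R^\circ$. Every $\chi\in X$ extends to a relation, because $\cl(k)/R^\circ$ embeds in $(\cl(k)\times\hat B)/\Lambda$.

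Suppose that $U$ is cyclic. Send $\chi\in X$ to $2\theta_\chi$ if $\epsilon$ is a homomorphism, and to $\theta_\chi$ otherwise. By Lemma \ref{action} this is a homomorphism $X\to U$. Its kernel vanishes on $R$, by Lemma \ref{quadratic} in the first case and by (\ref{theta}) in the second. So $R/R^\circ$ is cyclic, and its order is at most $2$.

Suppose that $U$ is not cyclic. The group $\gal(k(\mu_{2^\infty})/k)\subseteq\Z_2^\times$ has at most three characters of order $2$, so $U$ contains them all. Hence $k(\sqrt{-1})/k$ is unramified at all places. Since $\st(K/k)=\prod_v[\rho_v]$, Lemma \ref{bad} shows that all of $X$ vanishes on $R$. So $R=R^\circ$.

In both cases $\rt(k,G)$ is a union of cosets of $R^\circ$ which contains $R^\circ$ and generates $R$, and $[R:R^\circ]\leq2$. Hence $\rt(k,G)=R$.

For the last assertion, let $x$ be realized by a tame $\rho:\Gamma\to G$. Let $S\supseteq S_0$ contain the ramified places of $\rho$ and the divisors of the discriminant of $k(\mu_s)/\Q$. By Lemma \ref{bad}, the element $x^{-1}\prod_{v\in S}[\rho'_v]$ is killed by every relation. It also has $2$-power order modulo $\Lambda$. Indeed $x^2\in\Lambda$, the first component of $[\rho'_v]$ is trivial, and $\rho'_v$ is trivial on a subgroup of $2$-power index. So this element lies in $\Lambda$, and we apply Proposition \ref{crit} to the family $(\rho'_v)$.
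\end{proof}

\begin{proposition}\label{cyclic}
Suppose that $G$ has a nontrivial cyclic $2$-Sylow subgroup $G_2$. Then
\[\rt(k,G)=\rt(k,G_2)^{n/2^a}\,\V(k,G).\]
This set is a group and, for every $s$, each of its classes is realized by an extension satisfying $P(s)$.
\end{proposition}
\begin{proof}
By \cite[(6.17) and (6.20)]{Mc} (see also \cite{AM}), $\rt(k,G_2)$ is a group, and each of its classes is realized by an extension unramified at any given finite set of prime ideals. By Burnside's transfer theorem, $G=N\rtimes G_2$ with $N$ of odd order $n/2^a$.

$\subseteq$\quad Let $K/k$ be a tame $G$-extension and put $K_0=K^N$. The class $\st(K/K_0)$ is that of the square root of the discriminant. The formula for Steinitz classes in a tower then gives
\[\st(K/k)=\st(K_0/k)^{\#N}y,\qquad y=\prod_\p[\p]^{\frac{n}{e_\p}\frac{e'_\p-1}2},\]
where $e_\p$ is the ramification index of $\p$ and $e'_\p$ is its odd part. Let $\tau$ generate the inertia group at $\p$, and let $\tau_2$ be its $2$-part. The class $[\p]$ lies in $W(k,E_\tau)\subseteq W(k,E_{\tau_2})$, and twice its exponent in $y$ is $i(\tau)-i(\tau_2)$. So $y^2\in\V(k,G)$.

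If $\tau_2\ne1$, the $2$-adic valuation of this exponent is at least that of $i(\tau_2)$. If $\tau_2=1$, it is at least $a$, and $[\p]^{n/2}\in\V(k,G)$. So an odd power of $y$ also lies in $\V(k,G)$, and therefore $y\in\V(k,G)$.

$\supseteq$\quad We use Fr\"ohlich's idelic discriminant \cite{Fr} to express the Steinitz class in local terms. Each character $\chi$ of $\cl(k)$ is equal to $2\psi$ for some character $\psi$ of $\Gamma$, because the obstruction in $H^2(\Gamma,\mu_2)$ is locally trivial everywhere. Fix such a $\psi$ for each $\chi$, and view it as an id\`ele class character.

Consider the Galois algebra attached to a tame $\rho:\Gamma\to G$. Let $d$ be the discriminant of a $k$-basis, and let $d_v$ be that of a local integral basis (any basis if $v$ is archimedean). Then $d_v=d\alpha_v^2$, where the id\`ele $(\alpha_v)$ represents the Steinitz class $\st(\rho)$. Thus
\[\chi(\st(\rho))=\sum_v\psi_v(d_v).\]
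Each term depends only on the conjugacy class of $\rho_v$, since $2\psi$ is everywhere unramified. At a finite place where $\psi$ is unramified and $\rho$ has inertia image $\langle\tau\rangle$, the term is $i(\tau)\psi(\p_v)$.

Now take for $F$ a finite Galois extension which contains $\mu_{n^3}$ and trivializes all the $\psi$. Let $K_0/k$ be a tame $G_2$-extension, given by $\rho_0:\Gamma\to G_2\subseteq G$, so that $\st(\rho_0)=\st(K_0/k)^{\#N}$. Without changing this class, we may assume $\rho_0$ unramified at the divisors of the discriminant of $k(\mu_s)/\Q$. Prescribe the restrictions of $\rho_0$ on a set $S\supseteq S_0$ containing these primes and those ramified in $K_0$. They satisfy (\ref{recip}).

For each factor $x^{i(\tau)}$ of a given $y\in\V(k,G)$, add two new places as in Lemma \ref{clone}, with $j=1$ and $j=-1$. This preserves (\ref{recip}), and the two places together contribute $i(\tau)\chi(x)$ to the sum above. Places which split in $F$ contribute nothing. So Corollary \ref{grunwald} gives an extension satisfying $P(s)$, with Steinitz class $\st(K_0/k)^{\#N}y$.
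\end{proof}

\begin{theorem}\label{main}
Let $k$ be a number field and let $G$ be a finite solvable group. Then $\rt(k,G)$ is a subgroup of $\cl(k)$, and
\[\W(k,G)^2\subseteq\rt(k,G)\subseteq\W(k,G).\]
For every $s$, each class of $\rt(k,G)$ is the Steinitz class of a $G$-extension satisfying $P(s)$.
\end{theorem}
\begin{proof}
Combine (\ref{upper}), Theorem \ref{odd} and Propositions \ref{crit}, \ref{noncyclic} and \ref{cyclic}.
\end{proof}

In particular, $\rt(k,G)$ and $\W(k,G)$ have the same odd part. For every $k$, the $2$-part is determined by Propositions \ref{crit} and \ref{cyclic}. It takes a simple form when $U$ is trivial, which is the case if some prime of $k$ above $2$ has odd ramification index over $\Q$.

\begin{theorem}\label{formula}
Let $G$ be solvable of even order, with $2$-Sylow subgroups of order $2^a$ and exponent $2^h$. Suppose that $k(\mu_{2^\infty})$ meets the Hilbert class field of $k$ only in $k$. Let $C$ be the $2$-part of $\cl(k)$. Then the $2$-part of $\rt(k,G)$ is
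\[\begin{cases}
C^{2^{a-h}}&\text{if the elements of order not divisible by $2^h$ form a subgroup of index $2$,}\\
C^{2^{a-h-1}}&\text{otherwise.}
\end{cases}\]
\end{theorem}
\begin{proof}
The first case is the one in which $\epsilon$ is a homomorphism. Let $\tau$ have order $2^h$. Since $E_\tau\subseteq k(\mu_{2^\infty})$, class field theory gives $W(k,E_\tau)=\cl(k)$. Hence
\[C^{2^{a-h}}\subseteq\V(k,G)\subseteq\rt(k,G).\]
If the $2$-Sylow subgroups are cyclic, then $h=a$ and $\epsilon$ is a homomorphism, so we are done.

Suppose that they are noncyclic. If $\epsilon$ is a homomorphism, Lemma \ref{quadratic} gives the opposite inclusion for the $2$-part. If it is not, then $U=0$ and Lemma \ref{action} show that a character $\chi$ of $2$-power order which vanishes on $\rt(k,G)$ has $\theta_\chi=0$. The converse holds by (\ref{theta}). The common kernel in $C$ of these characters is $C^{2^{a-h-1}}$.
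\end{proof}

\end{document}
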